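\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{{\rm X}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Mass}{\mathbb{M}}
\newcommand{\cM}{\mathbf{M}}
\newcommand{\cN}{\mathbf{N}}
\newcommand{\cW}{\mathbf{W}}
\newcommand{\Der}{\mathfrak{X}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\LIP}{\operatorname{LIP}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\df}{\operatorname{def}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Structure of metric $k$-currents]{Structure of metric $k$-currents: approximation by products of normal $1$-currents and uniform convexity}
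\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exterior products of metric $1$-currents in a Banach space are always metric currents if and only if the space has an equivalent $2$-uniformly convex norm. The main tool is a commutator estimate for isometric actions of the free group.

This extends the approximation theorem of Bate, Caputo, Tak\'a\v{c}, Valentine and Wald from $1$-currents to currents of every dimension. In a finite dimensional quasiconvex closed subset of such a space, the metric $k$-currents are exactly the limits in mass of sums of products of $k$ normal $1$-currents.

In $\R^d$, where the flat chain conjecture was recently disproved, we obtain a pointwise description of metric currents for all $k$ and $d$: a current $\tau\mu$ of finite mass is metric if and only if $\tau$ lies in the $k$-th exterior power of the decomposability bundle of $\mu$.
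\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A metric $k$-current, in the sense of Ambrosio and Kirchheim \cite{AK}, is a multilinear functional $T(f,\pi_1,\dots,\pi_k)$ of Lipschitz functions on a complete metric space $\X$ which is local, has finite mass and is jointly continuous in $\pi_1,\dots,\pi_k$. We write $\cM_k(\X)$ for the space of these currents and $\cN_k(\X)$ for the normal ones. The geometric content of the definition is hidden in the continuity axiom. The flat chain conjecture proposed to make it explicit, by asserting that $\cN_k$ is dense in $\cM_k$.

For $k=1$ this is correct. It was shown by Schioppa \cite{Sch} under a finite dimensionality assumption, which Bate, Caputo, Tak\'a\v{c}, Valentine and Wald removed.

\begin{theorem}[{\cite[Theorem 1.3]{BCTVW}}]\label{thm:source}
If $\X$ is complete, separable and quasiconvex, then $\cN_1(\X)$ is dense in $\cM_1(\X)$ for the mass norm.
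\end{theorem}

Arroyo-Rabasa and Bouchitt\'e \cite{ARB} independently characterised the spaces in which this conclusion holds. The conjecture is also true for $d$-currents in $\R^d$, by De Philippis and Rindler \cite{DPR}. However, Alberti, Bellettini, Marchese and Tak\'a\v{c} \cite{ABMT} have just shown that it fails in $\R^d$ whenever $2\le k<d$. So Theorem \ref{thm:source} does not extend literally to $k\geq2$, and one is left without a geometric description of metric $2$-currents even in $\R^3$. The purpose of this paper is to give such a description, in a form which for $k=1$ is the conclusion of Theorem \ref{thm:source}.

\subsection{Approximation in every dimension}

Let $\mu$ be a finite Radon measure on $\X$. A $1$-current whose mass measure is at most a multiple of $\mu$ has the form $D\mu(f,\pi)=\int f\,D\pi\dd\mu$, where $D\colon\Lip(\X)\to L^\infty(\mu)$ is a \emph{derivation}. Derivations form an $L^\infty(\mu)$-module $\Der(\mu)$. The \emph{product} of $D_1,\dots,D_k\in\Der(\mu)$ is the functional
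\begin{equation}\label{eq:product}
(D_1\wedge\dots\wedge D_k)\mu\,(f,\pi_1,\dots,\pi_k):=\int f\det(D_i\pi_j)\dd\mu .
\end{equation}
We denote by $\cW_k(\X)$ the linear span of the products, over all $\mu$, in which every $D_i\mu$ is normal. Thus $\cW_1(\X)=\cN_1(\X)$.

A product is a \emph{precurrent} \cite{Sch}: it is alternating and satisfies the axioms of a current, except that it is only required to be continuous in each $\pi_j$ separately. It need not be a current. Williams \cite{Wil} showed that the product of the two horizontal fields of the Heisenberg group is not one. Our first result identifies the Banach spaces in which this cannot happen.

\begin{theorem}[Product theorem, cf.\ Theorems \ref{thm:sufficient} and \ref{thm:necessary}]\label{thm:A}
Let $\B$ be a Banach space and $k\geq2$. Every product \eqref{eq:product} on $\B$ is a metric $k$-current if and only if $\B$ has an equivalent $2$-uniformly convex norm.
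\end{theorem}

So products are currents in $\R^d$, in Hilbert spaces and in $L^p$ for $1<p\le2$, but not always in $\ell^1$ or in $\ell^p$ for $p>2$.

We call $\X$ \emph{finite dimensional} if every module $\Der(\mu)$ is finitely generated. Doubling spaces and spaces of finite Hausdorff dimension are examples; see \cite[Section 1.2]{BCTVW} and the references there.

\begin{theorem}[Approximation theorem, cf.\ Section \ref{sec:structure}]\label{thm:B}
Let $\X$ be complete, separable and quasiconvex. Suppose that $\X$ is finite dimensional and has a biLipschitz embedding into a $2$-uniformly convex Banach space. Then, for every $k\geq1$, every $k$-precurrent on $\X$ is a metric current, and
\begin{equation}\label{eq:B}
\cM_k(\X)=\overline{\cW_k(\X)}^{\,\Mass},
\end{equation}
where the closure is taken among precurrents.
\end{theorem}

For $k=1$, Theorem \ref{thm:source} gives \eqref{eq:B} without finite dimensionality or an embedding. In higher dimension neither can be dropped. The Heisenberg group is geodesic and doubling, and $\cW_2\not\subset\cM_2$ there. In Proposition \ref{prop:hilbert} we show that \eqref{eq:B} fails, for each $k\geq 2$, in a compact convex subset of $\ell^2$.

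\subsection{Old and new results in Euclidean space}

Let $V(\mu,x)\subset\R^d$ be the decomposability bundle of Alberti and Marchese \cite{AM16}, along which every Lipschitz function is differentiable $\mu$-almost everywhere.

\begin{theorem}[Metric currents in $\R^d$, cf.\ Section \ref{sec:structure}]\label{thm:C}
Let $2\le k\le d$ and let $T=\tau\mu$ be a classical $k$-current in $\R^d$, with $\mu$ finite and compactly supported and $\tau\in L^1(\mu;\Lambda_k\R^d)$. The following are equivalent.
\begin{itemize}
\item[(i)] $T$ is induced by a metric $k$-current.
\item[(ii)] $T\llcorner \mathrm{d}x_{i_1}\wedge\dots\wedge \mathrm{d}x_{i_{k-1}}$ is a flat $1$-chain for all $i_1,\dots,i_{k-1}$.
\item[(iii)] $\tau(x)\in\Lambda_kV(\mu,x)$ for $\mu$-a.e.\ $x$.
\item[(iv)] $T$ is induced by an element of $\cW_k(\R^d)$.
\end{itemize}
\end{theorem}

In particular, $\mu$ is the mass measure of a metric $k$-current exactly when $\dim V(\mu,x)\geq k$ almost everywhere. The new implication is (iii)$\Rightarrow$(i). It says that Jacobians of Lipschitz maps along $V(\mu,\cdot)$ are weakly continuous, however singular $\mu$ is.

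\textbf{A note on related work.}
The representation of currents by derivations is due to Schioppa \cite{Sch}. With Theorem \ref{thm:source}, it readily gives the inclusion $\subset$ in \eqref{eq:B} and the necessity of (iii). Alberti, Bate and Marchese \cite[Theorem 5.3]{ABM} obtained \emph{separate} continuity from tangency to $V(\mu,\cdot)$. Joint continuity was known for flat chains, which are described by a bundle $V_k(\mu,x)\subset\Lambda_kV(\mu,x)$ \cite{AM23}. For the example of \cite{ABMT} it is proved there by an almost orthogonality argument tied to the construction. By Theorem \ref{thm:C}, it follows from (iii) alone. Hence any measure in $\R^3$ with $\dim V(\mu,\cdot)=2$ and $V_2(\mu,\cdot)=0$, such as the one announced by M\'ath\'e (see \cite[Section 4]{AM23}), carries a non-flat metric current. In a different direction, Bouafia and De Pauw \cite{BDP} distinguish flat chains from metric currents by means of tensor products of Lipschitz-free spaces.

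\subsection{Main ideas of the proof of the product theorem}

On a set where the derivations have almost constant directions, $\mu$ is almost invariant under small translations in those directions. For $k=2$, optimal transport corrects the two translations into measure preserving maps. These do not commute, so they generate an action of the free group, and the integral of a Jacobian becomes a matrix coefficient of their commutator.

We compare this coefficient with its analogues at larger and larger scales, which tend to zero. The generators at each scale are random words in those of the previous scale. They are chosen so that uniform convexity makes the deviations from a linear motion square summable over the scales. A correction of the commutator then makes each comparison error quadratic in these deviations. The case $k>2$ follows by factoring a map into shears. For the converse, we tilt a family of planes along a martingale which is uniformly small but has a large square function.

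\subsection{Structure of the paper}

After the preliminaries in Section \ref{sec:prelim}, we prove the commutator estimate in Section \ref{sec:commutator}. The two implications of Theorem \ref{thm:A} occupy Sections \ref{sec:jacobians} and \ref{sec:necessary}. In Section \ref{sec:structure} we deduce Theorems \ref{thm:B} and \ref{thm:C} and give the example in $\ell^2$.

\section{Preliminaries}\label{sec:prelim}

Banach spaces are real. Measures, including mass measures, are finite and inner regular by compact sets. The Lipschitz constant of $f$ is $\LIP(f)$.

\subsection{Currents and derivations}

Let $T(f,\pi_1,\dots,\pi_k)$ be a multilinear functional of Lipschitz functions, with $f$ bounded. It is \emph{local} if it vanishes whenever some $\pi_j$ is constant near $\{f\neq0\}$. It has \emph{finite mass} if $|T(f,\pi)|\le\prod_j\LIP(\pi_j)\int|f|\dd\mu$ for some measure $\mu$. The least such measure is $\|T\|$, we set $\Mass(T)=\|T\|(\X)$, and $T$ extends to bounded Borel $f$. It is \emph{jointly continuous} if $T(f,\pi^n)\to T(f,\pi)$ whenever $\pi^n_j\to\pi_j$ pointwise with bounded Lipschitz constants. We set
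\[
\|T\|_*:=\sup\{|T(f,\pi)|:\ |f|\le1,\ \LIP(f)\le 1,\ \LIP(\pi_j)\le1\}\le\Mass(T).
\]
Locality and joint continuity pass to limits in $\|\cdot\|_*$. We identify currents on a closed subset with currents supported in it, as in \cite[Appendix B]{BCTVW}.

By \cite[Theorem 3.5]{AK}, a derivation satisfies the Leibniz rule, and $D\pi=D\pi'$ a.e.\ on $\{\pi=\pi'\}$. Also $D\pi^n\to D\pi$ weakly$^*$ in $L^\infty(\mu)$ if $\pi^n\to\pi$ pointwise with bounded Lipschitz constants. Polynomial approximation gives the chain rule for $C^1$ functions of finitely many Lipschitz functions.

On a separable Banach space $\B$, let $\Cyl$ be the class of Lipschitz functions $F(\ell_1,\dots,\ell_N)$ with $F\in C^1(\R^N)$ and $\ell_l\in\B^*$. Let $\Cyl_1$ consist of the $\varphi\in\Cyl$ with $|\varphi|\le1$ and $\LIP(\varphi)\le1$. Every Lipschitz $\varphi$ is a pointwise limit of functions in $\Cyl$ with no larger Lipschitz constant or supremum norm. Indeed, take a dense sequence $p_j$ and a norming sequence $\ell_l$ of unit functionals, and truncate and mollify
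\[
\min_{j\le n}\Big(\varphi(p_j)+\LIP(\varphi)\max_{l\le N_n}|\ell_l(\,\cdot-p_j)|\Big),
\]
with $N_n\to\infty$ fast enough. If $\B$ is also reflexive, then $\B^*$ is separable, and each $D\in\Der(\mu)$ determines a bounded Borel field $v\colon\B\to\B$ with $D\ell=\ell(v)$ for $\ell\in\B^*$. By the chain rule,
\begin{equation}\label{eq:field}
D\varphi=\partial_v\varphi\qquad\text{for }\varphi\in\Cyl.
\end{equation}

\subsection{Uniformly convex spaces}

A Banach space $\cE$ is \emph{$2$-uniformly convex} with constant $K\geq1$ if
\begin{equation}\label{eq:convex}
\Big\|\frac{x+y}2\Big\|^2+\frac1{K^2}\Big\|\frac{x-y}2\Big\|^2\le\frac{\|x\|^2+\|y\|^2}2\qquad\text{for all }x,y\in\cE.
\end{equation}
The inequality passes to $\ell^2$-sums, and to the norm $\|Y\|_2=(\E\|Y\|^2)^{1/2}$ of random vectors. All our random variables take finitely many values. We recall two standard consequences.

\begin{lemma}\label{lem:convex}
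Assume \eqref{eq:convex}. Every random vector $Y$ satisfies
\begin{equation}\label{eq:variance}
\|Y-\E Y\|_2^2\le2K^2\big(\|Y\|_2^2-\|\E Y\|^2\big).
\end{equation}
Given $\theta>0$, if $L$ is a large enough power of $2$, depending on $K$ and $\theta$, then all martingale differences $d_1,\dots,d_L$ satisfy
\begin{equation}\label{eq:type}
\|d_1+\dots+d_L\|_2\le\theta L\max_l\|d_l\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:variance}, apply \eqref{eq:convex} to $Y$ and $\E Y$, noting that $\|(Y+\E Y)/2\|_2\geq\|\E Y\|$. For \eqref{eq:type}, let $x$ and $y$ be the sums of the first and the second half of the $d_l$. Jensen's inequality gives $\|x-y\|_2\geq\|x\|_2$. Hence $\|x+y\|_2\le2(1-\frac1{4K^2})^{1/2}\max\{\|x\|_2,\|y\|_2\}$, and we iterate.
\end{proof}

A \emph{dyadic martingale} is a sequence $M_j=\sum_{i\le j}\sigma_id_i$, where the $\sigma_i$ are independent uniform signs and $d_i$ is a function of $\sigma_1,\dots,\sigma_{i-1}$. We put $S_j^2=\sum_{i\le j}\|d_i\|^2$.

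\begin{theorem}[{Pisier \cite[Theorem 3.1]{Pis}}]\label{thm:pisier}
If there is $C$ such that $\E S_j^2\le C\,\E\|M_j\|^2$ for all dyadic martingales in $\B$ and all $j$, then $\B$ has an equivalent $2$-uniformly convex norm.
\end{theorem}

\section{A commutator estimate for isometric actions of the free group}\label{sec:commutator}

Let $G$ be the free group on $u_1,u_2$ and let $\ab\colon G\to\Z^2$ be its abelianisation. If $G$ acts by linear isometries on a Banach space, we set $|\nabla z|:=\max_i\|u_iz-z\|$. This section is devoted to the following estimate. It is related to the vertical versus horizontal inequality of Lafforgue and Naor \cite{LN} for the Heisenberg group, but here no relation between the generators is available.

\begin{theorem}\label{thm:commutator}
Let $G$ act by linear isometries on a space $\cE$ satisfying \eqref{eq:convex} and on a Hilbert space $\cH$. Suppose that $z\in\cE$ and $f_1,f_2\in\cH$ satisfy
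\begin{equation}\label{eq:domination}
\|\gamma f_l-f_l\|\le\|\gamma z-z\|\qquad\text{for }\gamma\in\ker(\ab),\ l=1,2.
\end{equation}
Then, with $C$ depending only on $K$,
\[
|\langle f_1,(u_1u_2-u_2u_1)f_2\rangle|\le C\,|\nabla z|\,\big(|\nabla f_1|+|\nabla f_2|\big).
\]
\end{theorem}

Fix $\theta=1/24$ and $L\geq24$ such that \eqref{eq:type} holds. In this section $C$ depends only on $K$, and $O(t)$ denotes a random vector with $\|\cdot\|_2\le Ct$.

\subsection{Random words}

We define random elements $g_1^n,g_2^n$ of $G$, starting from $g_i^0=u_i$. Let $\{i,j\}=\{1,2\}$. Take copies $a_1,\dots,a_L$ of $g_i^n$, copies $b,\tilde b$ of $g_j^n$ and a uniform $\chi\in\{0,1\}$, all independent, and set
\begin{equation}\label{eq:words}
p:=b^\chi,\qquad q:=\tilde b^\chi,\qquad g_i^{n+1}:=p\,a_1\cdots a_L\,q^{-1}.
\end{equation}
Thus $\ab(g_i^n)=L^ne_i$. Let $w$ be a word in four letters $x_{\pm1},x_{\pm2}$. We denote by $w^{(n)}$ the random element of $G$ obtained by replacing each occurrence of $x_{\pm i}$ by an independent copy of $(g_i^n)^{\pm1}$, and we put $\ab(w):=\ab(w^{(0)})$.

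\begin{lemma}\label{lem:linear}
For each $z\in\cE$ there are vectors $M_1^n,M_2^n\in\cE$ and numbers $h_n(z)\geq0$ with $\sum_{n\geq0}h_n(z)^2\le C|\nabla z|^2$ such that, for every word $w$ with $\ab(w)=(v_1,v_2)$,
\begin{equation}\label{eq:linear}
\big\|L^{-n}(w^{(n)}z-z)-v_1M_1^n-v_2M_2^n\big\|_2\le C_w\,h_n(z).
\end{equation}
Here $C_w$ depends only on the length of $w$.
\end{lemma}

The proof uses a forward and a backward martingale, in the spirit of \cite{NPSS}.

\begin{proof}
Put $c_n(g):=L^{-n}(gz-z)$, so that $c_n(gg')=c_n(g)+gc_n(g')$ and $c_n(g^{-1})=-g^{-1}c_n(g)$. In the notation of \eqref{eq:words}, define
\[
M_i^0:=c_0(u_i),\qquad M_i^{n+1}:=\frac1L\sum_{l=1}^L\E\big[p\,a_1\cdots a_{l-1}M_i^n\big],
\]
and
\[
\eta_n:=\max_{i,i'\in\{1,2\}}\|(g_{i'}^n-1)M_i^n\|_2,\qquad\Delta_n:=\max_i\|c_n(g_i^n)-M_i^n\|_2 .
\]
Since $G$ acts isometrically, $\|(w^{(n)}-1)M_i^n\|_2\le |w|\eta_n$ for a word of length $|w|$. In particular $M_i^{n+1}=M_i^n+O(\eta_n)$. By the identities for $c_n$, it also follows that \eqref{eq:linear} holds with $h_n(z):=\Delta_n+\eta_n$. We have to bound the sum of the squares.

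\textsc{Step 1} (The oscillations $\eta_n$).
Apply \eqref{eq:variance} to $p\,a_1\cdots a_{l-1}M_i^n$, with an independent uniform $l\in\{1,\dots,L\}$. This vector has constant norm $\|M_i^n\|$ and mean $M_i^{n+1}$. The events $(\chi,l)=(0,1),(0,2),(1,1)$ have probability $1/(2L)$ each. Conditioned on them, $p\,a_1\cdots a_{l-1}$ has the law of $1$, $g_i^n$ and $g_j^n$ respectively. Therefore $\eta_n^2\le C\sum_i(\|M_i^n\|^2-\|M_i^{n+1}\|^2)$, and
\begin{equation}\label{eq:eta}
\sum_n\eta_n^2\le C|\nabla z|^2.
\end{equation}

\textsc{Step 2} (A formula for the means).
Let $m_i^n:=\E c_n(g_i^n)$. We construct a random vector $Y_i^n$ and a real random variable $s_i^n$, jointly distributed with $g_i^n$, such that
\begin{equation}\label{eq:mean}
m_i^n-M_i^n=\E\big[(g_i^n-1)Y_i^n\big],\qquad\|s_i^n\|_2\le1.
\end{equation}
Start with $Y_i^0=0$ and $s_i^0=0$. For the inductive step we drop $n$, drop $i$ where possible, and mark level $n+1$ by a prime. Let $(a_l,Y_l,s_l)$ be independent copies of $(g,Y,s)$, independent of $(b,\tilde b,\chi)$. Put $A:=a_1\cdots a_L$ and $t_l:=(a_{l+1}\cdots a_L)^{-1}$, and define
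\begin{align*}
\hat Y&:=\E Y+\sum_lt_l(Y_l-\E Y),& Y'&:=\big(q\hat Y-c(q)\big)/L,\\
\hat s&:=\E s+\sum_l(s_l-\E s),& s'&:=(\hat s-\chi)/L.
\end{align*}
Then $\|\hat s\|_2\le\sqrt L$, so $\|s'\|_2\le1$. Let $P$ be the operator $\E g$. As $t_l$ is independent of $Y_l$, we have $\E\hat Y=\E Y$, and so
\[
\E[(A-1)\hat Y]=(P^L-1)\E Y+\sum_lP^{l-1}\big(\E[gY]-P\,\E Y\big)=\sum_lP^{l-1}(m-M).
\]
Next, $g'=pAq^{-1}$ gives
\begin{equation}\label{eq:expand}
L\,c'(g')=c(g')=p\sum_la_1\cdots a_{l-1}c(a_l)+c(p)-g'c(q).
\end{equation}
The elements $p$ and $q$ have the same law and are independent of $(A,\hat Y)$. Taking means in \eqref{eq:expand}, we get
\[
L(m'-M')=\E[p]\,\E[(A-1)\hat Y]-\E[(g'-1)c(q)]=\E\big[(g'-1)(q\hat Y-c(q))\big].
\]
This is \eqref{eq:mean} at level $n+1$.

\textsc{Step 3} (Contraction).
Let $Z_i^n:=Y_i^n-s_i^nM_j^n$, where $j\neq i$, and $\zeta_n:=\max_i\|Z_i^n\|_2$. By \eqref{eq:mean} and the Cauchy--Schwarz inequality,
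\begin{equation}\label{eq:mM}
\|m-M\|\le\eta+2\zeta.
\end{equation}
Since $s_l$ is independent of $t_l$, we have
\[
\hat Y=\hat sM_j+\E Z+\sum_lt_l(Z_l-\E Z)+O(\eta).
\]
Read in the order $l=L,\dots,1$, the terms of the sum are martingale differences, so its norm is at most $2\theta L\zeta$. As $\hat s$ is independent of $q$, we have $\hat s\,qM_j=\hat sM_j+O(\eta)$. Moreover $\|c(q)-\chi M_j\|_2\le\Delta$ and $s'M_j=s'M_j'+O(\eta)$. Using $1/L\le\theta$, we obtain
\[
\zeta'\le3\theta\zeta+\theta\Delta+C\eta.
\]
Now write $c(a_l)=(c(a_l)-m)+(m-M)+M$ in the sum in \eqref{eq:expand}. The first parts give martingale differences in the order $l=1,\dots,L$, and contribute at most $2\theta L\Delta$. The second parts contribute at most $L(\eta+2\zeta)$, by \eqref{eq:mM}. The third parts add up to $LM'+O(\eta)$. Finally, $c(p)-g'c(q)$ is within $2\Delta$ of $\chi(1-g')M_j=O(\eta)$. Hence
\[
\Delta'\le4\theta\Delta+2\zeta+C\eta .
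\]
With $\theta=1/24$, the two inequalities give $\Delta'+8\zeta'\le\frac12(\Delta+8\zeta)+C\eta$. As $\Delta_0=\zeta_0=0$, it follows that $\sum_n\Delta_n^2\le C\sum_n\eta_n^2$, and we conclude by \eqref{eq:eta}.
\end{proof}

\subsection{A scale invariant commutator}

Let $\mathcal A$ be the free unital real algebra on $x_{\pm1},x_{\pm2}$, with the anti-involution $x_i^*=x_{-i}$. Its elements are finite sums $\sum\lambda_ww$ over words. Consider the $*$-invariant two-sided ideals
\begin{gather*}
J:=\Big\{\sum\lambda_ww:\sum\lambda_w=0\Big\},\qquad J_2:=\Big\{\sum\lambda_ww\in J:\sum\lambda_w\ab(w)=0\Big\},\\
I:=\operatorname{span}\{w-w':\ab(w)=\ab(w')\},\qquad I_1:=JI+IJ,\qquad I_2:=J_2I+IJ_2 .
\end{gather*}
Note that $J^2\subset J_2$. Let $\Phi$ be the endomorphism of $\mathcal A$ given by
\[
\Phi(x_{\pm i}):=\tfrac12\big(x_{\pm i}^L+x_jx_{\pm i}^Lx_{-j}\big),\qquad\{i,j\}=\{1,2\}.
\]
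It maps a word $w$ to an average of words with abelianisation $L\ab(w)$. So it preserves all these ideals, and acts on $U:=J/J_2\cong\R^2$ as multiplication by $L$. Put $\kappa:=x_1x_2-x_2x_1$.

\begin{lemma}\label{lem:algebra}
There is $y\in I_1$ such that $(\Phi-L^2)(\kappa+y)\in I_2$.
\end{lemma}

\begin{proof}
We first study $Q:=I/I_1$, writing $\equiv$ for congruence modulo $I_1$. Multiplying an element of $I$ by a word, on either side, does not change its class. By the usual presentation of $\Z^2$ as a monoid, $I$ is generated as an ideal by $\kappa$ and the four elements $r_i:=x_ix_{-i}-1$. Since $r_ix_i=x_ir_{-i}$, we have $r_i\equiv r_{-i}$. Thus $Q$ is spanned by $\kappa,r_1,r_2$.

For words $w,w'$, the class of $[w,w']:=ww'-w'w$ is antisymmetric. It is additive under concatenation, because $[ww'',w']=w[w'',w']+[w,w']w''$, and it vanishes for $w=x_ix_{-i}$. Hence $[w,w']\equiv\det(\ab(w),\ab(w'))\,\kappa$, and therefore
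\begin{equation}\label{eq:kappa}
\Phi(\kappa)\equiv L^2\kappa .
\end{equation}
Modulo $I_1+\R\kappa$, the letters of a word can be permuted. So if $\ab(w)=0$, then $w-1$ is congruent to $n_1r_1+n_2r_2$, where $n_i$ counts the letters $x_i$ in $w$. This gives $\Phi(r_1)=Lr_1+r_2$ and $\Phi(r_2)=r_1+Lr_2$ modulo $I_1+\R\kappa$. The eigenvalues of $\Phi$ on $Q$ therefore lie in $\Lambda:=\{L^2,L+1,L-1\}$.

Let $I':=JIJ+I_2$, so that $I_2\subset I'\subset I_1$. Because $J^2\subset J_2$, multiplication induces well defined surjections
\[
(U\otimes Q)\oplus(Q\otimes U)\to I_1/I',\qquad U\otimes Q\otimes U\to I'/I_2,
\]
and these commute with $\Phi$. So $I_1/I_2$ is finite dimensional, and the eigenvalues of $\Phi$ on it lie in $L\Lambda\cup L^2\Lambda$. This set does not contain $L^2$. Hence $\Phi-L^2$ is invertible on $I_1/I_2$. Since $(\Phi-L^2)\kappa\in I_1$ by \eqref{eq:kappa}, the required $y$ exists.
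\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:commutator}]
The formula $\rho_n(w):=\E\,w^{(n)}$ defines a $*$-homomorphism from $\mathcal A$ to the operators on $\cH$, and $\rho_{n+1}=\rho_n\circ\Phi$ by \eqref{eq:words}. We apply Lemma \ref{lem:linear} to $z$, and also to $f_1,f_2$ in $\cH$, which satisfies \eqref{eq:convex}. This gives
\begin{equation}\label{eq:bounds}
\|\rho_n(x)f_l\|\le C_xL^nh_n(f_l)\ \text{ for }x\in J_2,\qquad\|\rho_n(x)f_l\|\le C_xL^nh_n(z)\ \text{ for }x\in I.
\end{equation}
Indeed, for $x\in J_2$ the constant and linear terms in \eqref{eq:linear} cancel. If $\ab(w)=\ab(w')$, then \eqref{eq:domination} gives $\|w^{(n)}f_l-w'^{(n)}f_l\|\le\|w^{(n)}z-w'^{(n)}z\|$, and the linear terms for $z$ cancel.

Set $\varphi_n(x):=L^{-2n}\langle f_1,\rho_n(x)f_2\rangle$. Then $\varphi_n(xx')=L^{-2n}\langle\rho_n(x^*)f_1,\rho_n(x')f_2\rangle$. Using \eqref{eq:bounds}, and the bound $\|\rho_0(x)f_l\|\le C_x|\nabla f_l|$ for $x\in J$, we get
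\begin{align*}
|\varphi_n(x)|&\le C_x\,h_n(z)\big(h_n(f_1)+h_n(f_2)\big)&&\text{for }x\in I_2,\\
|\varphi_0(x)|&\le C_x\,|\nabla z|\big(|\nabla f_1|+|\nabla f_2|\big)&&\text{for }x\in I_1.
\end{align*}
Take $y$ from Lemma \ref{lem:algebra} and let $e:=(1-L^{-2}\Phi)(\kappa+y)\in I_2$. Both depend only on $L$. We have $\varphi_n(\kappa+y)-\varphi_{n+1}(\kappa+y)=\varphi_n(e)$. Also $\varphi_n(\kappa+y)\to0$, since each $\rho_n(w)$ is a contraction. Therefore
\[
\varphi_0(\kappa)=-\varphi_0(y)+\sum_{n\geq0}\varphi_n(e),
\]
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Weak continuity of Jacobians in \texorpdfstring{$2$}{2}-uniformly convex spaces}\label{sec:jacobians}

Let $\B$ be a separable Banach space satisfying \eqref{eq:convex}. We give $\R^k\times\B$ the norm $|x|+\|z\|$ and write $\partial_i$ for the derivative in $x_i$. For a measure $\nu$ on this space, the failure of invariance under $\R^k$ is measured by
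\[
\df(\nu):=\sup\Big\{\int\partial_i\varphi\dd\nu:\ \varphi\in\Cyl_1,\ 1\le i\le k\Big\}.
\]
In this section constants depend only on $K$ and $k$.

\begin{lemma}\label{lem:two}
Let $k\geq 2$, let $\nu$ be a compactly supported probability measure on $\R^k\times\B$, and let $\pi_1,\pi_2\in\Cyl_1$. Then
\[
\Big|\int(\partial_1\pi_1\,\partial_2\pi_2-\partial_2\pi_1\,\partial_1\pi_2)\dd\nu\Big|\le C\df(\nu)^{1/2},
\]
and the same holds for any other pair of coordinates.
\end{lemma}

\begin{proof}
Fix $\varepsilon$ with $\df(\nu)<\varepsilon\le2$, and fix $r>0$.

\textsc{Step 1} (Translations as linear isometries).
Let $\Gamma\in L^2(\R^k)$ be the Gaussian whose translates satisfy $\|\Gamma_x-\Gamma_{x'}\|^2=2(1-e^{-|x-x'|^2/2})$. The space $F:=L^2(\R^k)\oplus_2\B$ satisfies \eqref{eq:convex}. The map $\iota(x,z):=(\Gamma_x,z)\in F$ is $1$-Lipschitz, and
\[
\min\{|x-x'|,2\}+\|z-z'\|\le C\|\iota(x,z)-\iota(x',z')\| .
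\]
So there are $C$-Lipschitz functions $\hat\pi_l$ on $F$ with $\hat\pi_l\circ\iota=\pi_l$. Let $R_1,R_2$ be the commuting linear isometries of $F$ which translate the first component by $re_1$ and $re_2$. Then $R_i\iota(p)=\iota(p+re_i)$, and $\|R_iy-y\|\le r$ on the convex hull of the image of $\iota$.

Let $\psi$ be $1$-Lipschitz on $F$. The function $\varphi(x,z):=\psi(\iota(x,z))-\psi(\iota(0,z))$ is $2$-Lipschitz and bounded by $2$. Approximating it by functions in $\Cyl$ and integrating the definition of $\df(\nu)$ along translates, we get
\[
\int(\psi\circ R_i-\psi)\dd\iota_*\nu=\int\big(\varphi(p+re_i)-\varphi(p)\big)\dd\nu(p)\le2\varepsilon r .
\]
By Kantorovich duality, $\iota_*\nu$ and $(R_i)_*\iota_*\nu$ are at $1$-Wasserstein distance at most $2\varepsilon r$.

\textsc{Step 2} (Permutations).
Take empirical measures $\frac1N\sum_{a=1}^N\delta_{p_a}$ converging to $\nu$ in the $1$-Wasserstein distance, and put $y_a:=\iota(p_a)$. For large $N$, Birkhoff's theorem gives permutations $\sigma_1,\sigma_2$ with $\sum_a\|R_iy_a-y_{\sigma_ia}\|\le3\varepsilon rN$.

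We now remove the long jumps. Suppose that $\delta:=\|R_iy_a-y_{\sigma_ia}\|>r$. The segment from $y_a$ to $y_{\sigma_ia}$ has length at most $2\delta$. Divide it into pieces of length at most $r$ by at most $2\delta/r$ points, each with a new index. Redefine $\sigma_i$ so that it passes through these indices in order, and let the other permutation fix them. Doing this for all such $(a,i)$ produces an index set $\Omega$ with at most $12\varepsilon N$ new indices. Now $\|R_iy_a-y_{\sigma_ia}\|\le2r$ for all $a\in\Omega$, and the sum of these numbers is at most $C\varepsilon rN$. Hence
\begin{equation}\label{eq:L2}
\frac1N\sum_{a\in\Omega}\|R_i^{\pm1}y_a-y_{\sigma_i^{\pm1}a}\|^2\le C\varepsilon r^2 .
\end{equation}

\textsc{Step 3} (The commutator estimate).
Give each index the weight $1/N$, and let $\cH:=L^2(\Omega)$ and $\cE:=L^2(\Omega;F)$. Let $G$ act on them by $u_if:=f\circ\sigma_i$ and $u_iY:=R_i^{-1}(Y\circ\sigma_i)$. Since $R_1$ and $R_2$ commute, an element of $\ker(\ab)$ acts on both spaces by one and the same permutation of $\Omega$. So \eqref{eq:domination} holds for $f_l(a):=\hat\pi_l(y_a)$ and $z(a):=Cy_a$. We have $|\nabla f_l|\le Cr$, and $|\nabla z|\le C\sqrt\varepsilon\,r$ by \eqref{eq:L2}. Theorem \ref{thm:commutator} gives
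\[
\big|\langle(u_1^{-1}-1)f_1,(u_2-1)f_2\rangle-\langle(u_2^{-1}-1)f_1,(u_1-1)f_2\rangle\big|\le C\sqrt\varepsilon\,r^2 .
\]
By \eqref{eq:L2}, replacing $u_i^{\pm1}f_l(a)$ by $\hat\pi_l(R_i^{\pm1}y_a)$ costs at most $C\sqrt\varepsilon\,r^2$. After this, the new indices contribute at most $C\varepsilon r^2$, and at the old ones the factors are $\pi_l(p_a\pm re_i)-\pi_l(p_a)$. Divide by $r^2$ and let $N\to\infty$, then $r\to0$, then $\varepsilon\to\df(\nu)$.
\end{proof}

\begin{proposition}\label{prop:jacobian}
Let $k\geq 1$, let $\nu$ be a compactly supported probability measure on $\R^k\times\B$, and let $\pi_1,\dots,\pi_k\in\Cyl_1$. Then, with $\alpha:=2^{1-k}$,
\[
\Big|\int\det(\partial_i\pi_j)\dd\nu\Big|\le C\df(\nu)^{\alpha}.
\]
\end{proposition}

\begin{proof}
Consider first a shear $\Psi(p):=p+\pi(p)e_j$ with $3\pi\in\Cyl_1$, and put $\nu':=\Psi_*((1+\partial_j\pi)\nu)$. For $\varphi\in\Cyl_1$ and $\psi:=\varphi\circ\Psi$, the chain rule gives, for every $i$,
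\[
(\partial_i\varphi\circ\Psi)(1+\partial_j\pi)=\partial_i\psi+(\partial_i\psi\,\partial_j\pi-\partial_j\psi\,\partial_i\pi).
\]
By Lemma \ref{lem:two}, $\df(\nu')\le C\df(\nu)^{1/2}$. The total mass of $\nu'$ lies in $[2/3,4/3]$ and differs from $1$ by at most $\df(\nu)$.

For $|s|\le1/(4k)$ and $0\le j\le k$, let $\Psi_j(p):=p+s\sum_{i\le j}\pi_i(p)e_i$. These maps are bijective and their inverses are $\frac43$-Lipschitz. The map $\Psi_j\circ\Psi_{j-1}^{-1}$ is a shear as above, with $\pi=s\,\pi_j\circ\Psi_{j-1}^{-1}$. This function is in $\Cyl$ by the inverse function theorem in finitely many variables. So each of the measures $\nu_j:=(\Psi_j)_*(\det(\nabla_x\Psi_j)\,\nu)$ is obtained from the previous one by the operation $\nu\mapsto\nu'$. Normalising at each step, we find $\df(\nu_j)\le C\df(\nu)^{2^{-j}}$. Comparing total masses gives
\[
\Big|\int\det(\delta_{ij}+s\,\partial_i\pi_j)\dd\nu-1\Big|\le C\sum_{j<k}\df(\nu_j)\le C\df(\nu)^\alpha .
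\]
The expression inside the absolute value is a polynomial in $s$ of degree at most $k$. As the bound holds for all $|s|\le 1/(4k)$, it holds for the coefficient of $s^k$, with a larger $C$.
\end{proof}

\begin{theorem}\label{thm:sufficient}
Let $\X$ be a complete metric space with a biLipschitz embedding into a $2$-uniformly convex Banach space. Then every product \eqref{eq:product} on $\X$ is a metric current.
\end{theorem}

\begin{proof}
Pushing forward, and restricting to the closed span of the support of $\mu$, we may assume that $\X=\B$ is separable and satisfies \eqref{eq:convex}. It is then reflexive. Let $v_i$ be the field of $D_i$ given by \eqref{eq:field}. We may assume that $\|v_i\|\le1$. For a Borel set $A$, put
\[
\omega_A(t):=\sup\Big\{\Big|\int_A\det(D_i\pi_j)\dd\mu\Big|:\ \LIP(\pi_j)\le1,\ |\pi_j|\le t\Big\}.
\]
By separate continuity, it is enough to take $\pi_j\in\Cyl$ in the supremum. We claim that $\omega_A(t)\to0$ as $t\to0$.

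Let $0<\varepsilon<1$. Suppose first that $A$ is compact, that $\mu(A)>0$, and that $\|v_i-b_i\|\le\varepsilon$ on $A$ for some vectors with $\|b_i\|\le1$. Let $\mu_A$ be the normalised restriction of $\mu$ to $A$. Let $\rho$ be a smooth compactly supported probability density on $\R^k$ with $\int|\nabla\rho|\le\varepsilon$. Let $\nu$ be the image of $\rho\,\mathrm dx\otimes\mu_A$ under
\[
\Theta(x,p):=\Big(x,\ p/t-\sum_ix_ib_i\Big).
\]
For $\varphi\in\Cyl_1$, the function $\psi_x:=t\,\varphi(\Theta(x,\cdot))$ is $1$-Lipschitz and bounded by $t$, and
\[
(\partial_i\varphi)\circ\Theta=\partial_{x_i}(\varphi\circ\Theta)+\partial_{b_i}\psi_x .
\]
Hence $|\int\partial_i\varphi\dd\nu|\le2\varepsilon+\sup_x|\int D_i\psi_x\dd\mu_A|$. By the weak$^*$ continuity of $D_i$, the last term tends to zero with $t$, uniformly in $\varphi$. So $\df(\nu)\le3\varepsilon$ for small $t$.

Given $\pi_j\in\Cyl$ as in the definition of $\omega_A(t)$, the functions $\tilde\pi_j(x,z):=t^{-1}\pi_j(t(z+\sum_ix_ib_i))$ belong to $k\Cyl_1$, and $(\partial_i\tilde\pi_j)(\Theta(x,p))=\partial_{b_i}\pi_j(p)$. This differs from $D_i\pi_j(p)$ by at most $\varepsilon$ on $A$. Proposition \ref{prop:jacobian} now gives $\limsup_{t\to0}\omega_A(t)\le C\varepsilon^\alpha\mu(A)$. Up to a set of measure $\varepsilon$, any Borel set is a finite disjoint union of such compact sets. This proves the claim.

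By approximation with simple functions, the claim remains true with any bounded Borel weight in place of $\chi_A$. It also applies to minors of every order, as $k$ was arbitrary.

Finally, let $\pi_j^n\to\pi_j$ pointwise with bounded Lipschitz constants, and let $A$ be compact. The functions $\phi_j^n:=\pi_j^n-\pi_j$ tend to zero uniformly on $A$. We truncate them so that they do so on $\B$, without changing them on $A$. Almost everywhere on $A$, the difference $\det(D_i\pi_j^n)-\det(D_i\pi_j)$ is a sum of minors of $(D_i\phi_j^n)$ of positive order, with bounded coefficients independent of $n$. By the claim,
\[
\int_Af\det(D_i\pi_j^n)\dd\mu\to\int_Af\det(D_i\pi_j)\dd\mu
\]
for bounded $f$. The integrands are uniformly bounded and $\mu(\B\setminus A)$ can be made arbitrarily small, so the product is jointly continuous.
\end{proof}

\section{Necessity of \texorpdfstring{$2$}{2}-uniform convexity}\label{sec:necessary}

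We now prove the other half of Theorem \ref{thm:A}. Like the example in \cite{ABMT}, our construction makes tangent planes oscillate at smaller and smaller scales. Here the oscillations follow a martingale, which we extract from Theorem \ref{thm:pisier} by the good-$\lambda$ method of Burkholder and Gundy.

\begin{lemma}\label{lem:martingale}
Suppose that $\B$ has no equivalent $2$-uniformly convex norm, and let $0<\delta\le1$. There is a dyadic martingale $(M_j)_{j\le N}$ in $\B$ with $\|M_j\|\le\delta$ such that $a_j:=\sum_{i\le j}\sigma_i\|d_i\|$ satisfies $|a_j|\le2$ and $\E a_N^2\geq1/16$.
\end{lemma}

\begin{proof}
Suppose that $\PP(S_N>1)\le1/8$ for every finite dyadic martingale bounded by $\delta$. Take any dyadic martingale $(M_j)_{j\le N}$, put $M^*:=\max_j\|M_j\|$, and let $t>0$. Let $\tau_1$ be the first $j$ with $S_{j+1}>t$. Let $\tau_2$ be the first $j$ with $\|M_j\|>\delta t/4$ or $\|d_{j+1}\|>\delta t/2$. Both are stopping times, equal to $\infty$ if there is no such $j$. On $\{\tau_1<\tau_2\}$, conditionally on the signs up to $\tau_1$, the sequence $(M_{j\wedge\tau_2}-M_{\tau_1})/t$, $j\geq\tau_1$, is a dyadic martingale bounded by $\delta$. If $S_N>2t$ and $M^*\le\delta t/4$, then $\tau_1<\tau_2=\infty$ and its square function exceeds $1$. Therefore
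\[
\PP(S_N>2t)\le\tfrac18\PP(S_N>t)+\PP(M^*>\delta t/4).
\]
Integrating against $2t\,\mathrm dt$ and using Doob's inequality, we get $\E S_N^2\le512\,\delta^{-2}\E\|M_N\|^2$. This contradicts Theorem \ref{thm:pisier}.

So some martingale bounded by $\delta$ has $\PP(S_N>1)>1/8$. Note that $\|d_i\|\le\delta$. Stop it when $|a_j|\geq1$ for the first time, so that $|a_j|\le2$. With probability at least $1/16$ it is stopped, or else with probability at least $1/16$ it is not stopped and $S_N>1$. For the stopped martingale $\E a_N^2=\E S_N^2$, so in both cases $\E a_N^2\geq1/16$.
\end{proof}

\begin{theorem}\label{thm:necessary}
If $\B$ has no equivalent $2$-uniformly convex norm and $k\geq2$, then some product of $k$ derivations on $\B$ is not a metric current.
\end{theorem}

\begin{proof}
The space is infinite dimensional. After renorming, $\B=\R^k\times\B_0$ with norm $|x|+\|z\|$, and $\B_0$ has no equivalent $2$-uniformly convex norm. Concatenate the martingales of Lemma \ref{lem:martingale} in $\B_0$ for $\delta=2^{-n}$, $n\geq1$, using fresh signs. We obtain a dyadic martingale with $\|M_j\|\le1$, divided into blocks by times $0=j_0<j_1<\cdots$.

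\textsc{Step 1} (Plates).
A \emph{plate} $P$ of generation $j$ has a label $\sigma\in\{\pm1\}^j$ and a weight $m_P>0$. It is the image of a closed coordinate cube $Q\subset[0,1]^k$ under a map $\phi(x)=(x,z+x_2M_j(\sigma))$ with $z\in\B_0$. It carries the measure $\mu_P:=m_P\,\phi_*(\mathcal L^k\llcorner Q)/|Q|$ and the $1$-currents
\[
T_{P,i}(f,\pi):=\frac{m_P}{|Q|}\int_Q(f\circ\phi)\,\partial_i(\pi\circ\phi)\dd x,\qquad1\le i\le k.
\]
Each generation will be a finite disjoint family of plates, in which each label has total weight $2^{-j}$. We denote the sums over generation $j$ by $\mu^j$ and $T_i^j$. Generation $0$ is $[0,1]^k\times\{0\}$.

To define the children of $P$, write $d_{j+1}(\sigma)=tu$ with $t\in[0,1]$ and $\|u\|=1$. Take $0<H<1$, an even integer $m$, an integer $N$ and $0<\lambda<1$. Divide $Q$ into $m^k$ equal cubes $Q'$. Give them signs $\epsilon=\pm1$ which depend only on the position in the $x_1$ direction, and alternate in that direction. For each $Q'$, with centre $c$, and each $1\le l\le N$, there is a child with label $(\sigma,\epsilon)$ and weight $m_P/(Nm^k)$, namely
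\[
\phi'(x):=\phi(x)+(0,w(x)u),\qquad w(x):=lH/N+\epsilon t(x_2-c_2),\qquad x\in c+\lambda(Q'-c).
\]
The children of $P$ are disjoint and lie within $H+1/m$ of $P$. So the new generation is disjoint if $H$ and $1/m$ are small.

\textsc{Step 2} (The currents $T^j_i$ change little).
Integration by parts in $x_i$ shows that translating a plate by $v$ changes its currents by at most $C\|v\|$ in $\|\cdot\|_*$, where $C$ depends on the size of its cube. Let $F$ and $\Pi$ be the compositions of $f$ and $\pi$ with $(x,w)\mapsto\phi(x)+(0,wu)$. As $N\to\infty$ and $\lambda\to1$, the sum of the $i$-th currents of the children of $P$ thus converges in $\|\cdot\|_*$ to
\[
(f,\pi)\mapsto\frac{m_P}{|Q|H}\int_Q\int_{s(x)}^{s(x)+H}F\,\big(\partial_i\Pi+\delta_{i2}\,\epsilon(x)\,t\,\partial_w\Pi\big)\dd w\dd x,
\]
where $|s(x)|\le1/m$. Let $(f,\pi)$ be admissible for $\|\cdot\|_*$. Replacing $s$ by $0$ costs at most $C/(mH)$. Integration by parts in $w$ shows that $x\mapsto H^{-1}\int_0^HF\,\partial_w\Pi\dd w$ is $(C/H)$-Lipschitz. As $\epsilon$ alternates, the term containing $\epsilon$ is also at most $C/(mH)$. What remains is an average of translates of $T_{P,i}$ by vectors of length at most $H$.

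We choose $H$ small, then $m$ large, then $N$ and $\lambda$. In this way $\|T_i^{j+1}-T_i^j\|_*\le2^{-j}$, with $H+1/m$ as small as we like. Since $T_i^j(f,x_l)=\delta_{il}\int f\dd\mu^j$, the measures $\mu^j$ are Cauchy in the bounded Lipschitz distance, and converge weakly to a Radon probability measure $\mu$. The limits $T_i$ of the $T^j_i$ are local and continuous, and $|T_i(f,\pi)|\le2\LIP(\pi)\int|f|\dd\mu$. Hence $T_i=D_i\mu$, with $D_i\in\Der(\mu)$ and $D_ix_l=\delta_{il}$.

\textsc{Step 3} (Test functions).
We use the remaining freedom in $H+1/m$. Consider the $n$-th block, and let $a_j$ be its scalar martingale from Lemma \ref{lem:martingale}. For $j_{n-1}\le j\le j_n$ we define an $\R^2$-valued map $\xi^j$ on the union of the plates of generation $j$. Put $\xi^{j_{n-1}}:=0$ and, on a child of $P$,
\[
\xi^{j+1}(\phi'(x)):=\xi^j(\phi(x))+\big(t\psi(x_1),\,w(x)\big),
\]
where $\psi$ is a sawtooth function with $\psi'=\epsilon$ and $|\psi|\le1/m$. By induction,
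\begin{equation}\label{eq:affine}
\xi^j(x,z)=a_j(\sigma)\,(x_1,x_2)+\mathrm{const}\qquad\text{on each plate with label }\sigma.
\end{equation}
On the union of the children of one plate, $w$ is a $1$-Lipschitz function of the point, so the components of $\xi^{j+1}$ are $3$-Lipschitz there. Different plates of generation $j$ are at positive distance. So the difference quotients of $\xi^{j+1}$ between their children are arbitrarily close to difference quotients of $\xi^j$, if $H+1/m$ is small. We can therefore ensure that, throughout the block, the components of $\xi^j$ have Lipschitz constant less than $4$ and supremum norm less than $2^{-n}$.

Extend $\xi^{j_n}$ by \eqref{eq:affine} to disjoint open neighbourhoods $U_P$ of the plates of generation $j_n$, so small that these bounds persist. Then extend it to a map $(\pi_1^n,\pi_2^n)$ on $\B$ with the same bounds. We require all descendants of $P$ to stay in the interior of a fixed closed neighbourhood of $P$ contained in $U_P$. This imposes finitely many open conditions at each later generation, and it gives $\mu(U_P)=m_P$. By locality and \eqref{eq:affine},
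\[
(D_1\wedge\dots\wedge D_k)\mu\,(1,\pi_1^n,\pi_2^n,x_3,\dots,x_k)=\E a_{j_n}^2\geq\tfrac1{16}.
\]
Since $\pi_1^n$ and $\pi_2^n$ are $4$-Lipschitz and tend to zero uniformly, the product is not jointly continuous.
\end{proof}

\section{Structure of metric \texorpdfstring{$k$}{k}-currents}\label{sec:structure}

We begin with a form of Schioppa's representation theorem \cite{Sch}. We include the short proof.

\begin{lemma}\label{lem:representation}
Let $T$ be a $k$-precurrent such that $\Der(\|T\|)$ is finitely generated. Then $T$ is a limit in mass of finite sums of products.
\end{lemma}

\begin{proof}
Put $\mu:=\|T\|$ and write $T(f,\pi)=\int f\,\langle\pi_1,\dots,\pi_k\rangle\dd\mu$. The bracket is alternating and is a derivation in each entry. Let $D_1,\dots,D_N$ generate $\Der(\mu)$, and put $\mathbf D\pi:=(D_1\pi,\dots,D_N\pi)$.

Given a set of positive measure, choose Lipschitz functions $g_1,\dots,g_m$, with $m\geq 0$ maximal, such that $\mathbf Dg_1,\dots,\mathbf Dg_m$ are linearly independent on a subset $A$ of positive measure. Shrink $A$ so that their Gram determinant is bounded away from zero. By maximality, every Lipschitz $\pi$ satisfies $\mathbf D\pi=\sum_l(E_l\pi)\,\mathbf Dg_l$ a.e.\ on $A$. The coefficients $E_l$, extended by zero outside $A$, are $L^\infty$-combinations of the $D_i$, so they are derivations. It follows that $D\pi=\sum_l(E_l\pi)\,Dg_l$ on $A$ for every $D\in\Der(\mu)$. Using this in each entry of the bracket gives
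\[
T\llcorner A=\sum_{l_1<\dots<l_k}\big(\langle g_{l_1},\dots,g_{l_k}\rangle E_{l_1}\wedge E_{l_2}\wedge\dots\wedge E_{l_k}\big)\mu .
\]
By exhaustion, countably many disjoint such sets $A$ cover almost all of $\X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Products are currents by Theorem \ref{thm:sufficient}, and so are limits in mass of their sums. By Lemma \ref{lem:representation}, every precurrent is such a limit. It remains to approximate a product $(D_1\wedge\dots\wedge D_k)\mu$ by elements of $\cW_k(\X)$.

By Theorem \ref{thm:source}, there are $N_i\in\cN_1(\X)$ with $\Mass(N_i-D_i\mu)\le\varepsilon$. Put $\lambda:=\mu+\sum_i\|N_i-D_i\mu\|$ and $\rho:=\mathrm d\mu/\mathrm d\lambda$. Then $D_i\mu=(\rho D_i)\lambda$ and $N_i=E_i\lambda$, where $\rho D_i$ and $E_i$ are derivations in $\Der(\lambda)$ with bounds independent of $\varepsilon$. Exchanging one factor at a time, we see that $(E_1\wedge\dots\wedge E_k)\lambda\in\cW_k(\X)$ is within $C\varepsilon$ in mass of
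\[
(\rho D_1\wedge\dots\wedge\rho D_k)\lambda=\rho^{k-1}(D_1\wedge\dots\wedge D_k)\mu .
\]
Finally, $\int(1-\rho^{k-1})\dd\mu\le k\int(1-\rho)\dd\lambda\le k^2\varepsilon$.
\end{proof}

Quasiconvexity was used only through Theorem \ref{thm:source}. It can therefore be replaced by the density of $\cN_1(\X)$ in $\cM_1(\X)$, that is, by the connectedness condition of \cite{ARB}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use three known facts about a compactly supported $1$-current $v\mu$ of finite mass in $\R^d$, $d\geq2$.
\begin{itemize}
\item[(a)] It is induced by a metric current if and only if it is a flat chain (\cite[Section 11]{AK} and \cite{Sch}).
\item[(b)] It is a flat chain if and only if $v(x)\in V(\mu,x)$ for $\mu$-a.e.\ $x$ (\cite[Theorem 1.2]{AM23} and \cite[Theorem 6.4]{AM16}).
\item[(c)] If it is a flat chain, there is a compactly supported $R$ of finite mass with $\partial R=\partial(v\mu)$ and $\|R\|\perp\mu$ (\cite[Proposition 3.3]{AM23}).
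\end{itemize}
Fixing $k-1$ entries of a metric $k$-current gives a metric $1$-current, so (i) implies (ii) by (a). A $k$-vector lies in $\Lambda_kV$ if all its contractions with $(k-1)$-covectors lie in $V$, so (ii) implies (iii) by (b). Theorem \ref{thm:sufficient} shows that (iv) implies (i).

Assume (iii). Since $V(|\tau|\mu,\cdot)=V(\mu,\cdot)$ almost everywhere for $|\tau|\mu$ \cite[Proposition 2.9]{AM16}, we may assume $|\tau|=1$. Let $v_i(x)$ be the orthogonal projection of $e_i$ onto $V(\mu,x)$. This projection fixes $\tau$. So, in terms of the coordinates $\tau_I$ of $\tau$, we have $\tau=\sum_I\tau_I\,v_{i_1}\wedge\dots\wedge v_{i_k}$. By (b) and (c) there are normal currents $N_i=v_i\mu-R_i$ with $\|R_i\|\perp\mu$. Let $A$ be a Borel set which carries $\mu$ and is null for every $\|R_i\|$. Put $\lambda:=\mu+\sum_i\|R_i\|$ and write $N_i=E_i\lambda$ with $E_i\in\Der(\lambda)$. Then $T$ is induced by
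\[
\sum_I\chi_A\tau_I\,(E_{i_1}\wedge\dots\wedge E_{i_k})\lambda .
\]
The coefficients can be absorbed into the measure. Each is a difference of two functions $w^{k-1}$ with $w$ bounded between positive constants, and
\[
w^{k-1}(E_{i_1}\wedge\dots\wedge E_{i_k})\lambda=(wE_{i_1}\wedge\dots\wedge wE_{i_k})(\lambda/w),\qquad(wE_i)(\lambda/w)=N_i .
\]
This proves (iv).
\end{proof}

We finish by showing that both conclusions of Theorem \ref{thm:B} need finite dimensionality as soon as $k\geq2$.

\begin{proposition}\label{prop:hilbert}
For each $k\geq2$ there are a compact convex set $\X\subset\ell^2$ and $T\in\cM_k(\X)$ with $\Mass(T-S)\geq1$ for every $S\in\cW_k(\X)$. Moreover, $\X$ carries a $k$-precurrent which is not a current.
\end{proposition}

\begin{proof}
Let $\X:=[0,1]\times[0,1]^{k-2}\times\prod_{l\geq1}[0,2^{-l}]$, with coordinates $(t,y,x_1,x_2,\dots)$, and let $\mu$ be the product of the uniform probability measures. The partial derivatives are derivations, and $\sum_l(\partial_{x_l}\pi)^2\le\LIP(\pi)^2$ a.e.\ by Rademacher's theorem. Let $J_n(\pi)$ be the Jacobian of $(\pi_1,\dots,\pi_k)$ in the variables $(x_{2n-1},x_{2n},y)$. The Cauchy--Schwarz inequality gives $\sum_n|J_n(\pi)|\le k!\prod_j\LIP(\pi_j)$. So, for any Borel functions $r_n\colon[0,1]\to\{\pm1\}$, the currents
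\[
T_n(f,\pi):=\int f\,r_n(t)J_n(\pi)\dd\mu
\]
have a sum $T:=\sum_nT_n$ which is alternating and local, and has finite mass.

Let $(f,\pi)$ be admissible for $\|\cdot\|_*$. By \cite[Proposition 5.1]{AK}, applied to a $k$-dimensional box, the integral of $fJ_n(\pi)$ in $(x_{2n-1},x_{2n},y)$ is a Lipschitz function of $t$, with a constant depending only on $n$ and $k$. If $r_n$ alternates fast enough, then $\|T_n\|_*\le2^{-n}$, and $T$ is a current. We have $T(r_n,x_{2n-1},x_{2n},y)=1$. On the other hand, a derivation $D$ with respect to any measure on $\X$ satisfies $\sum_l(Dx_l)^2\le C$ a.e., as one sees by testing on linear functions. By dominated convergence, $S(r_n,x_{2n-1},x_{2n},y)\to0$ for $S\in\cW_k(\X)$. Hence $\Mass(T-S)\geq1$.

Now take $r_n\equiv1$. In each term of $J_n(\pi)$, two different functions $\pi_j$ are differentiated in the $x$ variables. So if all but one of the $\pi_j$ are fixed, the Cauchy--Schwarz inequality shows that $\sum_nT_n(f,\pi)$ converges uniformly when the remaining one has bounded Lipschitz constant. Thus $T$ is separately continuous. It is not a current, because $T(1,x_{2n-1},x_{2n},y)=1$ while $x_l\to0$ uniformly on $\X$.
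\end{proof}

\end{document}
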